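\documentclass[11pt]{amsart}

\usepackage{amssymb,eucal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\sfJ}{\mathsf{J}}
\newcommand{\sfU}{\mathsf{U}}
\newcommand{\sfV}{\mathsf{V}}
\newcommand{\sfZ}{\mathsf{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\QQ}{\mathbb{Q}}
\DeclareMathOperator{\ad}{\mathsf{ad}}

\begin{document}

\title[Rank One Groups with a Reflection]{Rank One Groups with a Reflection\\ and Structurable Algebras}
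\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Structurable division algebras give rise to Moufang sets, that is, to doubly transitive permutation groups with root groups. We prove a converse in characteristic zero that involves no linearity, topology or finiteness assumption. A Moufang set whose root groups are torsion-free and nilpotent of class two comes from a structurable division algebra if and only if it has an automorphism that fixes two points, inverts the abelianizations of their root groups, and has a proper Moufang set of fixed points.
\end{abstract}

\maketitle

\section{Introduction}

Let $\KK/\FF$ be a quadratic field extension of characteristic $0$. The special unitary group of the hermitian form $\bar x_1x_3+\bar x_2x_2+\bar x_3x_1$ is doubly transitive on the isotropic lines of $\KK^3$. The matrices
\[
u(a,z)=\begin{pmatrix}1&a&z-\frac12a\bar a\\0&1&-\bar a\\0&0&1\end{pmatrix},\qquad a,z\in\KK,\quad \bar z=-z,
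\]
form a nilpotent group of class two, which is normal in the stabilizer of one isotropic line and regular on the others. Conjugation by $\mathrm{diag}(t,1,t^{-1})$, $t\in\FF^\times$, sends $u(a,z)$ to $u(ta,t^2z)$. For $t=-1$ we obtain an involution that inverts this group modulo its commutator subgroup, and whose fixed points form a projective line over $\FF$.

A doubly transitive group with such a family of \emph{root groups} is called a \emph{Moufang set}. For nilpotent root groups the notion is essentially that of an abstract rank one group \cite{T}. In rank two, groups with root groups are coordinatized by fields, alternative algebras, Jordan algebras and related structures \cite{TW}. In rank one there are no commutator relations between different root groups from which coordinates could be read off.

For Lie algebras, coordinates are available in rank one as well as in higher rank. Those graded by the root system $\mathsf A_2$ are described by alternative algebras \cite{BM}. Benkart and Elduque \cite{BE} admitted in addition the natural $\fsl_3$-module and its dual, and found a structurable algebra of $2\times2$ matrices as a common eigenspace of two involutions. An arbitrary structurable algebra $\cA$ \cite{A1}, with space of skew elements $\cS$, yields a graded Lie algebra
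\[
\cK(\cA)=\cS_-\oplus\cA_-\oplus\cK_0\oplus\cA_+\oplus\cS_+
\]
with degrees $-2,\dots,2$, and the Lie algebras obtained in this way are characterized in \cite{A2,BS}. Let $G(\cA)$ be the group generated by $G_\pm(\cA)=\exp\ad(\cA_\pm\oplus\cS_\pm)$. Boelaert, De Medts and Stavrova \cite{BDS}, extending the work of De Medts and Weiss \cite{DW} on Jordan algebras, attached Moufang sets to structurable division algebras by means of these groups. They showed that in characteristic $\ne2,3$ the Moufang sets of all simple algebraic groups of relative rank one occur.

\begin{example}
The unitary group above corresponds to $\cA=\KK$. The exceptional groups of relative rank one with nonabelian root groups correspond to algebras of the following dimensions.
\[
\begin{tabular}{|c||c|c|c|c|c|c|c|c|}
\hline
type&${}^{3,6}\mathsf D_4$&${}^2\mathsf E_6$&$\mathsf E_7$&$\mathsf E_8$&$\mathsf F_4$&${}^2\mathsf E_6$&$\mathsf E_7$&$\mathsf E_8$\\ \hline
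$\dim\cA$&8&20&32&56&8&16&32&64\\ \hline
$\dim\cS$&1&1&1&1&7&8&10&14\\ \hline
\end{tabular}
\]
The first four are forms of $2\times2$ matrix algebras of the kind met in \cite{BE}. The others are forms of tensor products of composition algebras.\qed
\end{example}

The converse problem is to recognize $G(\cA)$ from its action as a permutation group. The finite unitary groups were recognized by Suzuki \cite{Su} and O'Nan \cite{O}. For infinite groups with nonabelian root groups, the recognition theorems in \cite{BDS} start from an algebraic group, and those of Gr\"uninger \cite{G1} start from a module on which the root groups act cubically.

Here no linear structure is assumed. Our main result (Theorem \ref{th:main}) says that the involution seen in the unitary group suffices. If the root groups of a Moufang set are torsion-free of class two, and if it has such an involution, then it comes from a structurable division algebra, of possibly infinite dimension. The condition is also necessary. We do not decide whether the involution exists automatically in the proper case, and we do not treat positive characteristic or higher nilpotency class.

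The fixed points of the involution form a Moufang set with abelian root groups. In Section \ref{se:jordan} we coordinatize it by a Jordan algebra. Gr\"uninger \cite{G2} did this under a finiteness assumption that is not available to us, so a full proof is given. Section \ref{se:hua} shows that the Hua maps of the whole Moufang set, restricted to the center of a root group, vary quadratically along each coset of that center. In Section \ref{se:struct} this produces a faithful module whose $\fsl_2$-constituents have dimension at most three, and from the module we obtain the Lie algebra.

\section{Moufang sets with a reflection}

Groups act on the left, ${}^gx=gxg^{-1}$, and $\sfU^\#$ denotes the set of nontrivial elements of a group $\sfU$. Let $X$ be a set with $|X|\ge3$, and for each $p\in X$ let $\sfU_p$ be a group of permutations that fixes $p$ and is regular on $X\setminus\{p\}$. An \emph{automorphism} is a permutation $g$ with ${}^g\sfU_p=\sfU_{gp}$ for all $p$. These data form a \emph{Moufang set} $\MM$ if the group $G$ generated by the root groups $\sfU_p$ consists of automorphisms. Then $G$ is doubly transitive, and $\MM$ is \emph{proper} if $G$ is not sharply doubly transitive.

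Fix two points $0,\infty$ and put $\sfU=\sfU_\infty$, $\sfV=\sfU_0$. These two groups generate $G$. For a nonzero integer $t$, a \emph{homothety of ratio $t$} is an automorphism $\delta$ fixing $0$ and $\infty$ such that $\delta$ induces the $t$-th power map on $\sfU/[\sfU,\sfU]$ and $\delta^{-1}$ induces the $t$-th power map on $\sfV/[\sfV,\sfV]$. A \emph{reflection} is a homothety of ratio $-1$.

A structurable algebra $\cA$ is a \emph{division algebra} if every nonzero element is conjugate invertible. In terms of $\cK(\cA)$, this means that for every $0\ne x\in\cA_+$ there is $y\in\cA_-$ such that $\ad[x,y]$ is the grading derivation. We say that $\MM$ is \emph{coordinatized} by $\cA$ if some isomorphism $G\to G(\cA)$ carries $\sfU$ and $\sfV$ onto $G_+(\cA)$ and $G_-(\cA)$. This determines $\MM$, because $X$ can be identified with the set of conjugates of $\sfU$.

\begin{theorem}\label{th:main}
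Let $\MM$ be a Moufang set whose root groups are torsion-free and nilpotent of class two. The following conditions are equivalent.
\begin{enumerate}
\item[(a)] $\MM$ is coordinatized by a structurable division algebra over $\QQ$.
\item[(b)] $\MM$ has homotheties of ratios $-1$ and $2$.
\item[(c)] $\MM$ has a reflection whose fixed points form a proper Moufang set.
\end{enumerate}
\end{theorem}

We begin with identities that hold in every Moufang set. Calculations of this kind go back to \cite{Su,O}; see also \cite{DS}. For $x\in\sfU^\#$, let $\hat x\in\sfV^\#$ be defined by $\hat x\infty=x0$. The inverse bijection is also denoted by a hat. Every element of $G$ that moves $\infty$ is uniquely a product $xny$, where $x,y\in\sfU$ and $n\in G$ interchanges $0$ and $\infty$. In particular,
\begin{equation}\label{eq:bruhat}
\hat x=x\,n_x\,x'
\end{equation}
with $x'\in\sfU^\#$. The same notation is used with $0$ and $\infty$ interchanged. It is compatible with conjugation by any automorphism that stabilizes $\{0,\infty\}$.

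Rewrite \eqref{eq:bruhat} as $x=\hat x\,n_x^{-1}({}^{n_x}x')^{-1}$, as ${}^{n_x}x'=x^{-1}n_x^{-1}({}^{n_x}\hat x)$, and as $\hat x^{-1}=x'^{-1}n_x^{-1}x^{-1}$. Uniqueness gives
\begin{equation}\label{eq:corners}
n_{\hat x}=n_{x^{-1}}=n_x^{-1},\qquad n_{x'}=n_x,\qquad {}^{n_x}\hat x=(x^{-1})',\qquad \widehat{x'^{-1}}=\hat x^{-1}.
\end{equation}
For $x,y\in\sfU^\#$ with $\hat x\hat y\ne1$, put $x*y=\widehat{\hat x\hat y}$. In $\hat x\hat y=xn_x(x'y)n_yy'$ we apply the first rewritten form to $x'y$ and obtain
\begin{equation}\label{eq:product}
x*y=x\cdot{}^{n_x}\widehat{x'y},\qquad n_{x*y}=n_x\,n_{x'y}^{-1}\,n_y.
\end{equation}

Now let $\sfU$ be torsion-free of class two. Then roots in $\sfU$ are unique when they exist, and $\sfU$ modulo its center is torsion-free. Hence
\[
\sfZ_p=\{u\in\sfU_p\mid u^2\in[\sfU_p,\sfU_p]\}
\]
is a nontrivial characteristic central subgroup of $\sfU_p$. We write $\sfZ=\sfZ_\infty$.

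\begin{lemma}\label{le:chain}
Let $\sigma$ be a reflection and $C$ its set of fixed points.
\begin{enumerate}
\item The centralizers of $\sigma$ in $\sfU$ and $\sfV$ are $\sfZ$ and $\sfZ_0$, and $C$ is a Moufang set with root groups $\sfZ_p$, $p\in C$.
\item $\sigma$ is the only reflection. Hence $\sigma^2=1$, and $\sigma$ commutes with every automorphism that stabilizes $\{0,\infty\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Commutators are fixed by $\sigma$, and so is $\sfZ$, by uniqueness of roots. Conversely, if ${}^\sigma u=u$, then $u^2=u\,{}^\sigma u\in[\sfU,\sfU]$. The same holds at $0$ and, after conjugation by $\sfZ$, at every point of $C$. This gives (1).

Call the images of $C$ under $G$ \emph{chains}. We have $C=\sfZ0\cup\{\infty\}$. The stabilizer of $C$ is therefore doubly transitive on $C$ and contains the stabilizer of $0$ and $\infty$, so two points lie on exactly one chain. Any other reflection $\sigma_1$ also fixes $C$ pointwise, and $\lambda=\sigma^{-1}\sigma_1$ acts trivially on $\sfU/\sfZ$ and $\sfV/\sfZ_0$. For $p\notin C$ this gives $\lambda p\in\sfZ p\cap\sfZ_0p$. If $\lambda p\ne p$, the chain through $p$ and $\lambda p$ contains both $\infty$ and $0$, which is impossible. Thus $\lambda=1$.
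\end{proof}

By double transitivity, any two points $p,q$ then have a unique reflection $\sigma_{p,q}$.

\begin{proof}[Proof of {\rm(a)$\Rightarrow$(b)$\Rightarrow$(c)}]
The automorphism of $\cK(\cA)$ that acts as $t^i$ in degree $i$ normalizes $G_\pm(\cA)$. Since $[\cA_\pm,\cA_\pm]=\cS_\pm$, it induces a homothety of ratio $t$.

Assume (b), and let $\delta$ have ratio $2$. It induces the fourth power map on $\sfZ$, and $\delta^{-1}$ does so on $\sfZ_0$. If $C$ were improper, its group would contain just one element interchanging $0$ and $\infty$, and $\delta$ would commute with that element on $C$. Then $\delta$ would also induce the fourth power map on $\sfZ_0$, so that $s^{16}=s$ for all $s\in\sfZ_0$, a contradiction.
\end{proof}

The remaining sections prove (c)$\Rightarrow$(a).

\section{Jordan algebras}\label{se:jordan}

In this section only, we consider a proper Moufang set whose root group $\sfU=\sfJ$ is abelian and torsion-free. We write $\sfJ$ additively and identify $x\in\sfJ$ with the point $x0$. By Segev's theorem \cite{Se} the Moufang set is special, that is, $x'=x$ for all $x$. By \cite[Prop.~4.6 and Sec.~5]{DS}, $\sfJ$ is then a vector space over $\QQ$, $\widehat{tx}=t^{-1}\hat x$ for $t\in\QQ^\times$, and $n_x^2=1$.

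Choose a \emph{unit} $e\ne0$, identify $s\in\sfV$ with $-{}^{n_e}s\in\sfJ$, and write $x^{-1}$ for $\hat x$. Then $n_x(y)=-Q_xy^{-1}$, where $Q_x=n_xn_e$ is a linear automorphism of $\sfJ$. We have $Q_e=1$ and $e^{-1}=e$, and we put $Q_0=0$ and $x*0=0$. The following identities hold whenever the inverses are defined (see \cite{DS}; the last two lines are \eqref{eq:product}):
\begin{gather}
\begin{gathered}
(tx)^{-1}=t^{-1}x^{-1},\quad Q_{tx}=t^2Q_x,\quad Q_xx^{-1}=x,\quad Q_{x^{-1}}=Q_x^{-1},\\
(Q_xy)^{-1}=Q_x^{-1}y^{-1},\qquad Q_{Q_xy}=Q_xQ_yQ_x,
\end{gathered}\label{eq:J1}\\
x*y=(x^{-1}+y^{-1})^{-1}=x-Q_x(x+y)^{-1}=y-Q_y(x+y)^{-1},\label{eq:J2}\\
Q_{x+y}=Q_xQ_{x^{-1}+y^{-1}}Q_y.\label{eq:J3}
\end{gather}
They imply
\begin{gather}
x^{-1}-(x+y)^{-1}=Q_x^{-1}(x*y)=(x+Q_xy^{-1})^{-1},\label{eq:J4}\\
a*(x+y)-a*x=Q_aQ_{a+x}^{-1}\bigl((a+x)*y\bigr),\label{eq:J5}\\
Q_{x+y}y^{-1}=Q_xy^{-1}+2x+y,\label{eq:J6}
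\end{gather}
the last one being \eqref{eq:J2} for the pair $(x+y,-x)$. Put
\[
Q_{x,y}=Q_{x+y}-Q_x-Q_y,\qquad D(x,y)=Q_{x+y}+Q_{x-y}-2Q_x-2Q_y.
\]

\begin{proposition}\label{pr:jordan}
$\sfJ$ is a Jordan division algebra with unit $e$, quadratic operators $Q_x$ and inverses $x^{-1}$.
\end{proposition}

By \cite[5.12]{DS} this holds as soon as $Q_{x,y}$ is biadditive, which is equivalent to the parallelogram law $D=0$. \emph{We assume $D\ne0$} and derive a contradiction from the identities above alone. They persist in ultrapowers, a device brought to this problem in \cite{G2}. They also persist under a change of unit from $e$ to $u$, which replaces $x^{-1}$ and $Q_x$ by $Q_ux^{-1}$ and $Q_xQ_u^{-1}$.

A \emph{cut} is a pair $(O,M)$ of proper subspaces such that every $x\ne0$ satisfies $x\in O$ or $x^{-1}\in M$. A \emph{ball} is a subspace $B\ne0,\sfJ$ such that
\[
B^\circ=\{0\}\cup\{x^{-1}\mid x\notin B\}
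\]
is a subspace. The model is a valuation ring with its maximal ideal, and the recovery of a valuation from such data is in the spirit of \cite{W}. A change of unit does not affect the existence of cuts, and it preserves balls.

\begin{lemma}\label{le:cut}
There is a cut.
\end{lemma}
\begin{proof}
The group algebra $\QQ[\sfJ]$ acts by translations $\tau_y$ on the space $\mathcal F$ of all maps $\sfJ\to\sfJ$ modulo the affine ones. Let $q_c\in\mathcal F$ be the class of $x\mapsto Q_xc$. It is linear in $c$, and \eqref{eq:J6} gives $(\tau_{ty}-1)q_{y^{-1}}=0$ for $t\in\QQ$.

Suppose that every $q_c$ is killed by a power of every $\tau_a-1$. Then $(r,s)\mapsto Q_{rx+sy}c$ is a polynomial function on $\mathbb Z^2$. It is homogeneous of degree two, so $D=0$. Hence there are $a,c$ and a prime ideal $\mathfrak p$ of $\QQ[\sfJ]$ that contains the annihilator of $q_c$ but not $\tau_a-1$. Take
\[
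O=\{y\mid \tau_{ty}-1\in\mathfrak p\text{ for all }t\in\QQ\},\qquad M=\{y\mid q_y=0\text{ in }\mathcal F_{\mathfrak p}\}.\qedhere
\]
\end{proof}

Replace $O$ by the span of the inverses of the elements outside $M$, and then $M$ by the span of the inverses of the elements outside the new $O$. We get a cut in which each member is obtained from the other in this way. For such a cut,
\begin{equation}\label{eq:cut}
x^{-1}\notin M\ \Rightarrow\ Q_xM\subseteq O,\qquad x\notin O\ \Rightarrow\ Q_x^{-1}O\subseteq M.
\end{equation}
Indeed, if $x^{-1}\notin M$ and $l\notin O$, then $x\in O$ and $(l-x)^{-1}\in M$, so $x-Q_xl^{-1}=x*(l-x)\in O$. The second implication is symmetric.

\begin{lemma}\label{le:ball}
A nonprincipal ultrapower $\sfJ^*$ of $\sfJ$ over $\mathbb N$ contains a ball.
\end{lemma}
\begin{proof}
Choose $u$ with $u^{-1}\notin M$ as the new unit, replacing $M$ by $Q_uM$. Then $e\notin M$, and $M\subseteq O$ by \eqref{eq:cut}. Fix $a\notin O$ and put $T=Q_a^{-1}$, so that $TO\subseteq M$. Call $f\ne0$ \emph{regular} if $f^{-1}\in e+M$ and $Q_fa\notin O$. The unit is regular. We claim that $f+y$ is regular whenever $f$ is regular and $y=Tl^{-1}$ with $l\notin O$.

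By \eqref{eq:cut}, $Q_fM\subseteq O$ and $Q_f^{-1}TQ_f^{-1}O=Q_{Q_fa}^{-1}O\subseteq M$. Thus $TQ_f^{-1}O\subseteq O$, and since $Ty^{-1}=l$ we get $Q_fy^{-1}\notin O$. As $f\in O$, it follows that $f+y\ne0$ and, by \eqref{eq:J4}, that $(f+y)^{-1}\in e+M$. In the same way $v=f-a^{-1}$ is nonzero with $v^{-1}\in e+M$, and $a^{-1}+y$ is nonzero with
\[
\eta:=a-(a^{-1}+y)^{-1}=(a^{-1}+l)^{-1}\in M.
\]
Subtracting the identities \eqref{eq:J2} for $(f,-v)$ and $(f+y,-v)$ gives
\[
Q_{f+y}a-Q_fa=y+Q_{f+y}\eta-Q_v\eta.
\]
This lies in $O$ by \eqref{eq:cut}, which proves the claim. Hence all of $e+TM$ is regular.

Since $(e+w)^{-1}+(e+w^{-1})^{-1}=e\notin 2e+M$, no $w\ne0$ has both $w$ and $w^{-1}$ in $TM$. So $x^{-1}\in M$ implies $x\notin T^2M$, and hence $x\notin T^3O$. For $x\ne0$ and all $n$ we obtain
\[
x\notin T^{-n}O\ \Rightarrow\ x^{-1}\in T^nM\ \Rightarrow\ x\notin T^{3-n}O.
\]
Thus the increasing union $B=\bigcup_{n\ge0}T^{-n}O^*$ has $B^\circ=\bigcap_{n\ge0}T^nM^*$. It does not contain the class of the sequence $(T^{-n}a)_n$.
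\end{proof}

We may therefore assume that $\sfJ$ contains a ball. The map $B\mapsto B^\circ$ is an inclusion-reversing involution on the set of balls, and $Q_xB$ is a ball with $(Q_xB)^\circ=Q_x^{-1}B^\circ$. By \eqref{eq:cut},
\begin{equation}\label{eq:ball}
x\in B\ \Rightarrow\ Q_xB^\circ\subseteq B,\qquad x\notin B\ \Rightarrow\ Q_x^{-1}B\subseteq B^\circ.
\end{equation}
For $x\notin B$ the map $y\mapsto x*y$ permutes $B$, so \eqref{eq:J4} gives
\begin{equation}\label{eq:coset}
(x+B)^{-1}=x^{-1}+Q_x^{-1}B.
\end{equation}
In particular, $Q_x^{-1}B$ then depends only on the coset $x+B$.

\begin{lemma}\label{le:line}
If $B$ is a ball and $x,b$ are linearly independent, then $Q_{x+tb}^{-1}B\subseteq Q_b^{-1}B$ for all but at most three $t\in\QQ$.
\end{lemma}
\begin{proof}
Applying ${}^\circ$ shows that the inclusion for $B$ is equivalent to the inclusion for $Q_bB^\circ$. One of these balls omits $b$, so we may assume $b\notin B$. Put $P=Q_b^{-1}B$. Then $b\in P^\circ$, and $B=Q_bP\subseteq P^\circ$. If $x\notin P^\circ$, the inclusion holds for all $t$ by \eqref{eq:ball}.

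Let $x\in P^\circ$. At most one $x+tb$ lies in $B$, and we show that among any three others, one satisfies the inclusion. After changing $x$, these are $u_0=x$, $u_1=x+sb$ and $u_2=x+tb$. Let $a^{-1}$ be a nonzero element of $\bigcap_iQ_{u_i}^{-1}B$. By \eqref{eq:coset}, $a+u_i\ne0$ and $a*u_i\in u_i+B$. Hence $R=Q_aQ_{a+x}^{-1}=Q_{a*x}Q_x^{-1}$ satisfies $RB=B$. Put $b_r=(b^{-1}+r(a+x)^{-1})^{-1}$. By \eqref{eq:J5}, $Rb_r\in b+B$ for $r=s,t$, so $b_s+B=b_t+B\ne B$. The affine subspace $(b_s+B)^{-1}$ contains $b_s^{-1}$ and $b_t^{-1}$, hence $b^{-1}$, and so it equals $b^{-1}+P$. Thus $(a+x)^{-1}\in P$. Since $x\in P^\circ$, this gives $a^{-1}\in P$.

We have shown that $\bigcap_iQ_{u_i}^{-1}B\subseteq P$, that is, $P^\circ\subseteq\bigcup_iQ_{u_i}B^\circ$. A subspace covered by finitely many subspaces lies in one of them, and the lemma follows.
\end{proof}

Let $Y\ne0$ be a finite-dimensional subspace. Call a nonempty $\QQ^\times$-stable set $\Omega\subseteq Y\setminus\{0\}$ \emph{thick} if, for all $b\in\Omega$ and $x\in Y$, it contains $x+tb$ for all but finitely many $t$. A finite intersection of thick sets is thick, as one sees by joining a point of one set to a point of another.

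\begin{lemma}\label{le:generic}
For every ball $B$, the family $Q_z^{-1}B$, $0\ne z\in Y$, has a least member, and the set of $z$ attaining it is thick.
\end{lemma}
\begin{proof}
Fix a basis of $Y$. By Lemma \ref{le:line}, we can move the coordinates of $z$ into $\{1,2,3,4\}$ one at a time, each time replacing $Q_z^{-1}B$ by a ball contained in it. So every member contains one of finitely many members. The same lemma shows that the family is directed downwards, and it gives the thickness.
\end{proof}

\begin{lemma}\label{le:local}
Let $B\subseteq F$ be balls, let $x,y\in F$ be linearly independent, and let $a\notin F$. If $Q_uQ_a^{-1}F\subseteq B$ for $u=x,y,x\pm y$, then $D(x,y)a^{-1}\in B$.
\end{lemma}
\begin{proof}
Put $a_0=a$, $a_1=x$ and $a_{k+2}=Q_{a_{k+1}}a_k^{-1}$. We have $a_{k+1}+ta_{k+2}=Q_{a_{k+1}}(a_{k+1}^{-1}+ta_k^{-1})$. So by \eqref{eq:J1} and \eqref{eq:J3}, the operator $R_t=Q_{a_k+ta_{k+1}}Q_{a_k}^{-1}$ does not depend on $k$. Now $a_0\notin B$ and $a_3=Q_xQ_a^{-1}x\in B$. Choosing $k$ with $a_k\notin B$ and $a_{k+1}\in B$, we get $R_tB=B$ from \eqref{eq:coset}.

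Adding \eqref{eq:J5} for $y$ and $-y$ and using \eqref{eq:J2} gives
\begin{multline*}
Q_{x+y}(a+x+y)^{-1}+Q_{x-y}(a+x-y)^{-1}-2Q_x(a+x)^{-1}\\
=Q_aQ_{a+x}^{-1}Q_y\bigl((a+x+y)^{-1}+(a+x-y)^{-1}\bigr).
\end{multline*}
By \eqref{eq:coset}, $Q_u(a+v)^{-1}\equiv Q_ua^{-1}\pmod B$ for $v\in F$ and the four listed $u$. Put $p=Q_ya^{-1}$ and $p'=p+\frac12D(x,y)a^{-1}$. The displayed identity for $a$, $a+x$ and $a/2$ yields
\[
p'\equiv R_1^{-1}p,\qquad p'\equiv R_1R_2^{-1}p,\qquad p'\equiv R_2^{-1}p\pmod B.
\]
Hence $p'\equiv R_1p'\equiv p$.
\end{proof}

\begin{lemma}\label{le:unit}
For a suitable unit there is a relation $1=\sum_ir_ih_iD(x_i,y_i)$, where $r_i\in\QQ$, each $h_i$ is a product of invertible operators $Q_s$, and $x_i,y_i$ are linearly independent.
\end{lemma}
\begin{proof}
If $D(x_0,y_0)c\ne0$, take $c^{-1}$ as the unit. Then $d=D(x_0,y_0)e\ne0$. In the algebra generated by the $Q_x$, work modulo the ideal $I$ generated by all $D(x,y)$. There $Q_{x,y}$ is bilinear.

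Let $x\ne0,-e$ and $w=x+Q_xe$. By \eqref{eq:J4} and \eqref{eq:J3}, $w^{-1}=x^{-1}-(x+e)^{-1}$ and $Q_w=Q_xQ_{x+e}=Q_{x+e}Q_x$. Also \eqref{eq:J3} gives $Q_{v,u}=Q_vQ_{v^{-1},u^{-1}}Q_u$. Applying this to $v=w,x,x+e$ we find $Q_{w,u}\equiv Q_{x+e}Q_{x,u}-Q_xQ_{x+e,u}$, that is,
\[
Q_{Q_xe,u}\equiv Q_{x,e}Q_{x,u}-Q_xQ_{e,u}\pmod I.
\]
This also holds for $x=0,-e$. The right side is quadratic in $x$, so $Q_{d,u}\in I$ for all $u$. Thus $I$ contains the invertible operator $Q_{d,d}=2Q_d$. Finally, $D(x,y)Q_s=Q_s^{-1}D(Q_sx,Q_sy)$, and $D$ vanishes on dependent pairs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:jordan}]
Take a relation as in Lemma \ref{le:unit}. Choose a finite set $S$ of nonzero elements, closed under inversion and containing $e,x_i,y_i,x_i\pm y_i$, and a number $m$, such that each $h_i$ is a product of at most $m$ operators $Q_s$ with $s\in S$.

There is a ball $B$ containing $e$, and $B^\circ\subseteq B$ by \eqref{eq:ball}. Each $s\in S$ lies in $B$ or in $Q_sB^\circ\subseteq Q_sB$. Lemma \ref{le:generic} for $B^\circ$ provides a ball $F_0$ containing all the $Q_sB$, and hence containing $S$.

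Let $Y$ be spanned by $S$ and one element outside $F_0$, and let $F_{k+1}$ be the least of the balls $Q_z^{-1}F_k$, $0\ne z\in Y$. Then $Q_sF_{k+1}\subseteq F_k$ for $s\in S$, and in particular $F_{k+1}\subseteq F_k$. Put $n=m+2$. By thickness there is $z\in Y\setminus F_0$ with $F_k=Q_z^{-k}F_0$ for all $k\le2n$.

The element $c=Q_z^{-n}z$ is not in $F_n$. Since $z^{-1}\in F_0^\circ\subseteq F_0$, we have $c=Q_z^{1-n}z^{-1}\in F_1\subseteq F_0^\circ$, so $c^{-1}\notin F_0$. Moreover $Q_cF_0=F_{2n-1}$, whence
\[
Q_sQ_cF_0\subseteq h_i^{-1}F_n\subseteq F_0\qquad(s\in S).
\]
Lemma \ref{le:local} gives $h_iD(x_i,y_i)c\in F_n$ for every $i$. Summing, we get $c\in F_n$, a contradiction.
\end{proof}

\section{Hua maps along a chain}\label{se:hua}

From now on, $\MM$ satisfies condition (c) of Theorem \ref{th:main}. Proposition \ref{pr:jordan} applies to $C$, so for any choice of unit $\sfZ$ is a Jordan division algebra, identified with $\sfZ_0$ as in Section \ref{se:jordan}. We write $\sfZ$ additively, and we write $x+z$ for the product of $x\in\sfU$ and $z\in\sfZ$. The Jordan inverse of $z$ is again denoted by $\hat z$ or $z^\wedge$, and $x^{-1}$ is the inverse in $G$.

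For $x\in\sfU^\#$, the \emph{Hua map} $\phi(x)\colon\sfZ_0\to\sfZ$ is the linear bijection $s\mapsto-{}^{n_x}s$. We put $\phi(1)=0$. Thus $\phi(z)=Q_z$ for $z\in\sfZ$, and $n_x$ acts on $C$ by $u\mapsto-\phi(x)\hat u$.

Define $\zeta\colon\sfU\to\sfZ$ by $2\zeta(x)=x\,{}^\sigma x$, and similarly on $\sfV$. Then
\begin{equation}\label{eq:zeta}
\begin{gathered}
\zeta(x+z)=\zeta(x)+z,\qquad\zeta(x^{-1})=-\zeta(x),\\
\zeta(xy)=\zeta(x)+\zeta(y)+\tfrac12[x,y].
\end{gathered}
\end{equation}
The set $\sfA=\{a\in\sfU\mid{}^\sigma a=a^{-1}\}$ of zeros of $\zeta$ meets every coset of $\sfZ$ exactly once.

For $x\in\sfU\setminus\sfZ$ and $z\in\sfZ^\#$ we have $z'=z$ and $x*z=z*x$. So \eqref{eq:product} gives
\begin{equation}\label{eq:C}
n_x\,n_{x'+z}^{-1}\,n_z=n_z\,n_{x+z}^{-1}\,n_x.
\end{equation}
Put $w={}^{n_x}\hat z=-\phi(x)\hat z$. By \eqref{eq:corners}, conjugation by $n_x$ takes $\hat z\hat x=\widehat{z*x}$ to $(x^{-1})'+w$. Therefore $n_{(x^{-1})'+w}=n_{x+z}n_z^{-1}n_x^{-1}$. Inserting this in \eqref{eq:C} for the pair $(x^{-1},w)$, and using $n_{x^{-1}+w}^{-1}=n_{x-w}$, we obtain
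\begin{equation}\label{eq:F}
n_{x-w}=n_w^{-1}\,n_z\,n_{x+z}^{-1}\,n_w\,n_x.
\end{equation}

\begin{lemma}\label{le:special}
For $x\in\sfU^\#$ we have $\zeta(x)=0$ if and only if $\zeta(\hat x)=0$. In that case $x'=x$ and $n_x^2=1$.
\end{lemma}
\begin{proof}
Suppose $\zeta(\hat x)=0$, so that $x\notin\sfZ$. Comparing the inverse of \eqref{eq:bruhat} with its conjugate by $\sigma$ gives $n_x^2=1$ and $x'={}^\sigma x^{-1}=x-2\zeta(x)$. By symmetry it suffices to prove $\zeta(x)=0$. Assume the contrary, and take $e=2\zeta(x)$ as the unit of $\sfZ$.

Put $R=\phi(x)$ and $q=Re$. Since $n_x$ is an involution, $\widehat{Ru}=R^{-1}\hat u$. Since $R=n_xn_e$ is an automorphism of $C$, it follows that $Q_{Ru}=RQ_uR$. In particular $R^2=Q_q$, so $R^ie=q^i$ for all $i\ge0$. The inverses of the nonzero polynomials in $q$ generate, with $q$, a field $\KK=\QQ(q)\subseteq\sfZ$, and $Q_{fg}=Q_fQ_g$ for $f,g\in\KK$, as in any Jordan division algebra. For a polynomial $f$ in $q$ we get $RQ_fR=Q_{qf}=R^2Q_f$. Hence $R$ and the $Q_f$, $f\in\KK^\times$, generate an abelian group $\Gamma$. Each $h\in\Gamma$ acts on $\KK$ as multiplication by $he$ and satisfies $\widehat{hu}=h^{-1}\hat u$. So the maps $u\mapsto-h\hat u$ are involutions of $C$, and a product of an odd number of them corresponds to the alternating product $h_1h_2^{-1}h_3\cdots$.

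Write $1$ for $e\in\KK$. Call $p\in\KK$ \emph{good} if $\phi(x+p)\in\Gamma$, and then put $\Phi(p)=\phi(x+p)e\in\KK^\times$. Thus $0$ is good and $\Phi(0)=q$. On $C$, equation \eqref{eq:C} together with $n_{x'}=n_x$ gives the first of the following rules, and \eqref{eq:F} for the pair $(x+p,u)$ gives the second.
\begin{enumerate}
\item[(i)] If $p$ is good, so is $p\pm1$, and $\Phi(p\pm1)=\Phi(p)$.
\item[(ii)] If $p$ and $p+u$ are good and $u\ne0$, then $p+\Phi(p)/u$ is good, and the value of $\Phi$ there is $\Phi(p)\Phi(p+u)/u^2$.
\end{enumerate}
It follows that $q/j$ is good and $\Phi(q/j)=q^2/j^2$ for every positive integer $j$.

Let $p$ and $p+u$ be good, with $u\ne0,1$, and put $P=\Phi(p)$. By (i) and (ii), $p+P$ is good and $\Phi(p+P)=P^2$. Apply (ii) three times, with base points $p$, $p+P$ and $p$:
\[
p+u\ \longmapsto\ p+\frac Pu\ \longmapsto\ p+\frac P{1-u}\ \longmapsto\ p+1-u.
\]
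The value of $\Phi$ is multiplied in turn by $P/u^2$, $u^2/(1-u)^2$ and $(1-u)^2/P$, so it is unchanged. Take $p=q/(2j)$ and $u=-p$, which is allowed for all but at most one $j$. Using (i) once more we get $\Phi(q/j)=\Phi(0)$. So $q=j^2$ for infinitely many $j$, which is absurd.
\end{proof}

Formula \eqref{eq:inverse} below is an abstract counterpart of the inversion formula found for structurable algebras in \cite{BDS}.

\begin{lemma}\label{le:linear}
For $x\in\sfU$ and $z\in\sfZ^\#$,
\begin{equation}\label{eq:linear}
\phi(x+z)\hat z=\phi(x)\hat z+2\zeta(x)+z.
\end{equation}
Moreover, $\sfZ$ is the center of $\sfU$.
\end{lemma}
\begin{proof}
Let $1\ne a\in\sfA$. By Lemma \ref{le:special}, $\hat a=an_aa$, so $n_a\sigma=a^{-1}(\hat a\sigma)a$. This automorphism fixes $a^{-1}0$ and inverts the abelianized root group at that point. It commutes with $\sigma$, so it does the same at $a0$. Hence $n_a\sigma=\sigma_{a0,a^{-1}0}$.

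For $x=a+z$ and $p=x0$, the reflection $\rho=\sigma_{p,\sigma p}$ is therefore ${}^z(n_a\sigma)$, and it sends $\infty$ to $\zeta(x)0$. Interchanging the roles of $0$ and $\infty$, it sends $0$ to $\zeta(\hat x)\infty$. On the other hand $\rho(0)=z+n_a(-z)$. Thus for $z\ne0$,
\begin{equation}\label{eq:inverse}
\zeta(\widehat{a+z})=\bigl(z+\phi(a)\hat z\bigr)^\wedge.
\end{equation}
This is odd in $z$, and $\phi(a^{-1})=\phi(a)$. Together with Lemma \ref{le:special}, it shows that $\zeta(\widehat{x^{-1}})=-\zeta(\hat x)$ for all $x\in\sfU\setminus\sfZ$. The same holds in $\sfV$. Applied to $\hat x$, it gives $\zeta(x')=\zeta(x)$ by \eqref{eq:corners}. Now ${}^{n_x}\hat x=(x^{-1})'$ yields
\begin{equation}\label{eq:skew}
\phi(x)\zeta(\hat x)=\zeta(x).
\end{equation}

For $x\in\sfZ$, \eqref{eq:linear} is \eqref{eq:J6}. For $x\notin\sfZ$ put $y=z*x$. By \eqref{eq:product} and \eqref{eq:skew},
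\begin{gather*}
\phi(y)=Q_z\phi(x+z)^{-1}\phi(x),\qquad \zeta(\hat y)=\hat z+\phi(x)^{-1}\zeta(x),\\
\zeta(y)=z-Q_z\phi(x+z)^{-1}\bigl(\zeta(x)+z\bigr).
\end{gather*}
Substituting these in \eqref{eq:skew} for $y$ gives \eqref{eq:linear}.

Finally, suppose that $1\ne a\in\sfA$ is central. Put $R=\phi(a)$ and let $s\ne0$ be the element \eqref{eq:inverse}. Applying $\zeta$ to $a*z=z*a$, with both sides given by \eqref{eq:product}, we get $-Rs=z-Q_zs$. But $\widehat{Ru}=R^{-1}\hat u$, so \eqref{eq:J2} gives $z-Q_zs=(\hat z+R^{-1}z)^\wedge=Rs$. Hence $s=0$, a contradiction.
\end{proof}

Equation \eqref{eq:linear} compares two Hua maps on a single vector. Their compatibility with inversion turns this into a statement about the maps themselves.

\begin{theorem}\label{th:quadratic}
For every $a\in\sfA$, the map $u\mapsto\phi(a+u)-Q_u$ is affine on $\sfZ$.
\end{theorem}
\begin{proof}
We may assume $a\ne1$. For $u\in\sfZ$, the map
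\[
\psi_u\colon z\longmapsto\bigl(\phi(a+u)\hat z\bigr)^\wedge=-{}^{n_{a+u}}z
\]
is linear. Fix $w\in\sfZ^\#$, and for $t\in\QQ$ with $tw\ne u$ put
\[
f_u(t)=tw+u+(t\psi_uw-\psi_uu)^\wedge.
\]
By \eqref{eq:linear}, $f_u(t)=\phi(a+tw)(tw-u)^\wedge$. So $f_u(t)^\wedge=\psi_{tw}(tw-u)$ is affine in $u$. For given $u,v$ and all but finitely many $t$, we therefore have
\begin{equation}\label{eq:rational}
f_{u+v}(t)^\wedge+f_0(t)^\wedge=f_u(t)^\wedge+f_v(t)^\wedge.
\end{equation}

This identity remains valid for Laurent series in an indeterminate $t^{-1}$. Indeed, by Zelmanov's classification \cite{Z}, the Jordan division algebra $\sfZ$ is either an associative division ring $\Delta$ or the set of hermitian elements of one, under the symmetrized product, or else it is the Jordan algebra of a quadratic form or an Albert algebra over a field $\FF$. In the first two cases the terms of \eqref{eq:rational} lie in the Ore division ring of fractions of $\Delta[t]$. In the last two cases they lie in $\sfZ\otimes_\FF\FF(t)$, inverses having the generic norm as denominator. In all cases, specialization of $t$ respects the operations outside a finite set, and an element that vanishes at infinitely many rational values is zero.

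Now $f_u(t)=tw+u+t^{-1}\phi(a+u)\hat w+O(t^{-2})$, and the geometric series gives
\[
f_u(t)^\wedge=t^{-1}\hat w-t^{-2}Q_w^{-1}u+t^{-3}Q_w^{-1}\bigl(Q_u-\phi(a+u)\bigr)\hat w+O(t^{-4}).
\]
Compare the coefficients of $t^{-3}$ in \eqref{eq:rational}. Since $w$ is arbitrary, the theorem follows.
\end{proof}

\section{Structurable algebras}\label{se:struct}

We now construct a module for $G$. For $q\in X$, let $T_q$ be the space of families $(s_p)_{p\ne q}$ with $s_p\in\sfZ_p$ and ${}^us_p=s_{up}$ for all $u\in\sfU_q$. It projects isomorphically onto each $\sfZ_p$, $p\ne q$, and $G$ acts by conjugation on the $\QQ$-vector space $\prod_qT_q$. For $s\in\sfZ_p$, let $\xi(s)$ be the element whose component at $q\ne p$ is the family through $s$, and whose component at $p$ is $0$. Then $g\xi(s)=\xi({}^gs)$, so the $\xi(s)$ span a submodule $\cW$. It is faithful, since for $s\ne0$ the point $p$ is the only zero of $\xi(s)$. We regard $G$ as a group of operators on $\cW$.

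Identify $T_{x0}$ with $\sfZ$ for $x\in\sfU$, and $T_\infty$ with $\sfZ_0$. An element $w$ of $\cW$ becomes a function $\sfU\to\sfZ$ together with a value at $\infty$. An element $y\in\sfU$ acts by $(yw)(x)=w(y^{-1}x)$ and preserves the value at $\infty$. For $z\in\sfZ$, $\xi(z)$ is the constant function $z$ with value $0$ at $\infty$. For $s\in\sfZ_0$,
\begin{equation}\label{eq:xi}
\xi(s)(x)=-\phi(x)s,\qquad\xi(s)(\infty)=s.
\end{equation}
Indeed, for $x\ne1$ the element of $\sfU_{x0}$ that sends $0$ to $\infty$ is $x(\widehat{x^{-1}})^{-1}x^{-1}$, and this lies in $\sfU n_x$.

\begin{lemma}\label{le:sl2}
Let $E,F$ be nilpotent operators on a vector space over $\QQ$, and put $n(t)=\exp(-tE)\exp(t^{-1}F)\exp(-tE)$. Suppose that ${}^{n(t)}F=-t^2E$ for all $t\in\QQ^\times$. Then $E$, $H=[E,F]$ and $F$ satisfy the relations of $\fsl_2$, and $n(t)n(1)^{-1}$ acts as $t^i$ on the $i$-eigenspace of $H$.
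\end{lemma}
\begin{proof}
The hypothesis reads $\exp(-t\ad E)F=-t^2\exp(-t^{-1}\ad F)E$. The coefficients of $t^2$ and $t^0$ give $[H,E]=2E$ and $[H,F]=-2F$. Since $E$ and $F$ are nilpotent, the space is a direct sum of finite-dimensional $\fsl_2$-modules, and the last assertion is a computation in $\mathsf{SL}_2(\QQ)$.
\end{proof}

Fix $z\in\sfZ^\#$. The module $\cW$ is spanned by $\xi(\sfZ)$ and the $\sfU$-translates of $\xi(\sfZ_0)$. By Theorem \ref{th:quadratic} and \eqref{eq:xi}, the group element $tz$ acts on $\cW$ as a polynomial of degree two in $t$, whose leading coefficient has image $\xi(\sfZ)$. Since $t\mapsto tz$ is a homomorphism, this polynomial is $\exp(tE)$, with
\[
E^3=0,\qquad E^2\cW=\xi(\sfZ).
\]
Likewise $t\hat z$ acts as $\exp(tF)$. Here $n(t)=n_{tz}$, and Lemma \ref{le:sl2} applies because $Q_{tz}\hat z=t^2z$. We obtain an eigenspace decomposition $\cW=\bigoplus_{i=-2}^2\cW_i$ for $H$, with $\cW_2=\xi(\sfZ)$. The element $\delta_t=n_{tz}n_z^{-1}$ of $G$ acts on $\cW_i$ as $t^i$. It fixes $0$ and $\infty$, and it acts on $\sfZ$ and $\sfZ_0$ as $t^2$ and $t^{-2}$.

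\begin{lemma}\label{le:unipotent}
We have $\delta_{-1}=\sigma$. Moreover $\sfU=\exp(\cL_1\oplus\cL_2)$, where $\cL_1=\log\sfA$ and $\cL_2=\log\sfZ$ are subspaces of operators of degrees $1$ and $2$.
\end{lemma}
\begin{proof}
Let $y\in\sfU$ commute with $\delta_{-1}$. Then $w=(y-1)\xi(\hat z)$ is fixed by $\delta_{-1}$. It is killed by $E^2$, since $y$ commutes with $E$ and fixes $\xi(\sfZ)$. So $w\in\cW_0\oplus\cW_2$, and $Ew\in\xi(\sfZ)$ is a constant function. By \eqref{eq:linear}, $E\xi(\hat z)$ is the function $2\zeta$. Hence $\zeta(y^{-1}x)-\zeta(x)$ is independent of $x$. By \eqref{eq:zeta}, $y$ is central, and so $y\in\sfZ$.

The involution $\delta_{-1}$ commutes with $\sigma$, so it preserves $\sfA$. By what was just shown, it has no nontrivial fixed point on the abelian group $\sfU/\sfZ$, and therefore inverts it. Thus it agrees with $\sigma$ on $\sfA$ and on $\sfZ$, and hence on $X$.

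Let $\cW_{\ge i}=\bigoplus_{j\ge i}\cW_j$. For $i=2,1,0,-1$ these spaces are $E^2\cW$, $E\cW\cap\ker E$, $E\cW+\ker E$ and $\ker E^2$, so they are $\sfU$-invariant. Let $\sfU^{(k)}$ consist of the $u\in\sfU$ with $(u-1)\cW_{\ge i}\subseteq\cW_{\ge i+k}$ for all $i$. On each quotient $\cW_{\ge i}/\cW_{\ge i+1}$ the reflection $\sigma$ is a scalar, so every $a\in\sfA$ acts there as its own inverse. The operators in $\log\sfZ$ have degree $2$, as conjugation by $\delta_2$ multiplies them by $4$. Thus $\sfU^{(1)}$ contains all squares, $\sfZ\subseteq\sfU^{(2)}$, and
\[
[\sfU^{(1)},\sfU^{(2)}]\subseteq\sfZ\cap\sfU^{(3)}=1.
\]
So $\sfU^{(2)}$ is central and equals $\sfZ$.

Taking the component of degree $1$ now embeds $\sfU^{(1)}/\sfZ$ in the space of operators of degree $1$, where $\delta_t$ acts as $t$. The image $\cL_1$ is therefore a subspace. Since $\sfU/\sfZ$ is torsion-free and its squares lie in the divisible group $\sfU^{(1)}/\sfZ$, we get $\sfU=\sfU^{(1)}$. For $a\in\sfA$ we have ${}^{\delta_2}a\in\sfA\cap a^2\sfZ=\{a^2\}$, so $\log a$ is homogeneous of degree $1$. Hence $\cL_1=\log\sfA$.
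\end{proof}

Conjugation by $n_z$ gives $\sfV=\exp(\cL_{-1}\oplus\cL_{-2})$ in the same way. The lemma also shows that the action of $\delta_t$ on $\sfU$ does not depend on $z$. Hence neither does $\delta_t$, nor $H$.

For the last step we use the following theorem of Allison \cite{A2}, in the form valid in arbitrary dimension due to Benkart and Smirnov \cite{BS}. \emph{Let $\cL=\bigoplus_{i=-2}^2\cL_i$ be a graded Lie algebra of characteristic $0$, generated by its components of nonzero degree. If there are $x\in\cL_1$ and $y\in\cL_{-1}$ such that $\ad[x,y]$ is the grading derivation, then $\cL$ modulo its center is isomorphic, as a graded Lie algebra, to $\cK(\cA)$ for a structurable algebra $\cA$.}

\begin{proof}[Proof of {\rm(c)$\Rightarrow$(a)} in Theorem \ref{th:main}]
Let $\cL=\sum_p\log\sfU_p$. This space is invariant under conjugation by $G$, and hence under $\ad\log\sfU_p$ for every $p$. So it is a Lie algebra. It is generated by $\log\sfU$ and $\log\sfV$, and graded by the action of the $\delta_t$.

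For $p\ne0$, the space $\log\sfU_p$ is conjugate to $\cL_1\oplus\cL_2$ by an element of $\sfV$. So $\cL$ vanishes in degrees above $2$, its component of degree $2$ is $\cL_2$, and its component of degree $1$ is $\cL_1+[\cL_2,\cL_{-1}]$. The symmetric statements hold in negative degrees. For each $z\in\sfZ^\#$, the odd part of $\cL$ is then a sum of two-dimensional modules for the corresponding copy of $\fsl_2$. Thus $[\log z,y]=-{}^{n_z}y\in\cL_1$ for $y\in\cL_{-1}$. It follows that
\[
\cL=\cL_{-2}\oplus\cL_{-1}\oplus\cL_0\oplus\cL_1\oplus\cL_2.
\]

Let $1\ne a\in\sfA$, and put $E_a=\log a$ and $F_a=\log\hat a$. By Lemma \ref{le:special} and \eqref{eq:corners}, $F_a\in\cL_{-1}$, $n_a=a^{-1}\hat aa^{-1}$ and ${}^{n_a}F_a=-E_a$. Conjugating by $\delta_t$ shows that $E_a,F_a$ satisfy the hypothesis of Lemma \ref{le:sl2}, with $n(t)=\delta_tn_a\delta_t^{-1}$. The element $n_a\delta_t^{-1}n_a^{-1}$ acts on $\sfU$ as $\delta_t$ does, so $n(t)n(1)^{-1}=\delta_t^2$. Hence
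\begin{equation}\label{eq:division}
[E_a,F_a]=2H.
\end{equation}
By the theorem just quoted, $\cL$ modulo its center is $\cK(\cA)$ for a structurable algebra $\cA$. Since $E_a$ is an arbitrary nonzero element of $\cL_1$, \eqref{eq:division} says that $\cA$ is a division algebra.

Conjugation defines a homomorphism $G\to G(\cA)$ that maps $\sfU$ and $\sfV$ onto $G_+(\cA)$ and $G_-(\cA)$. The Lie algebra $\cL$ is perfect, so an element of the kernel acts trivially on $\cL$. It then centralizes every $\sfU_p$ and fixes every point of $X$. Thus the homomorphism is an isomorphism.
\end{proof}

\begin{corollary}
Under the equivalent conditions of Theorem \ref{th:main}, the root groups are uniquely divisible, the reflection lies in $G$, and $G$ is a simple group.
\end{corollary}
\begin{proof}
The first two assertions follow from Lemma \ref{le:unipotent}. We have $[\delta_2,a]=a$ for $a\in\sfA$ and $[\delta_2,z]=3z$ for $z\in\sfZ$, so $G$ is perfect. A nontrivial normal subgroup $N$ is transitive on $X$, so $N\sfU$ contains every root group. Then $G/N$ is both nilpotent and perfect, and $N=G$.
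\end{proof}

\end{document}
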